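\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{caveat*}{Caveat}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cc}{\mathbf{c}}

\title[Symmetric products and concordance]{Symmetric products, Floer traces and the concordance of tight fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the fractional Dehn twist coefficient is a smooth concordance invariant of tight fibered knots in $S^3$. This proves Baker's conjecture, that concordant tight fibered knots are equal, whenever one of the knots is $T_{2,2g+1}$, $T_{3,4}$ or $T_{3,5}$. It also shows that a prime tight fibered knot is never concordant to a composite one. The argument uses sutured Floer homology, and can be read in terms of Auroux's description of bordered Heegaard-Floer theory by the symmetric products of a surface. The zeroth symmetric product of the fiber turns a concordance into a trace, and the first one sees the monodromy.
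\end{abstract}

\maketitle

\section{Introduction}

A fibered knot in $S^3$ is {\it tight} if its open book supports the tight contact structure. Equivalently, its Ozsv\'ath--Szab\'o invariant $\tau$ equals its genus \cite{Hedden}. Links of irreducible plane curve singularities, positive braid knots and positive L-space knots are tight, and so are their connected sums. Baker \cite{Baker} conjectured that smoothly concordant tight fibered knots are equal, and showed that a counterexample would disprove the slice-ribbon conjecture (see also \cite{Miyazaki,AT}). His conjecture would give a positive answer to Rudolph's question \cite{Rudolph} whether algebraic knots are independent in the concordance group.

\subsection{Concordance and monodromy}

Earlier work on these questions compares knots from prescribed families. Litherland \cite{Litherland} proved that torus knots are independent, and Casson--Gordon invariants handle certain iterated torus knots \cite{HKL,CKP}. Comparing a given knot with {\it all} tight fibered knots is harder, because a concordance does not relate the two monodromies in any evident way. In genus one the conjecture holds because the right-handed trefoil is the only example. As far as we know, it was open for every knot of genus at least two.

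Our main result is that a concordance does remember something about the monodromy $\varphi$ of $K$. Write $c(K)=c(\varphi)\in\mathbb{Q}$ for the {\it fractional Dehn twist coefficient}, which measures how much $\varphi$ rotates the boundary of the fiber \cite{HKM1}.

\begin{thm}\label{thm:main}
If two tight fibered knots $K_0,K_1\subset S^3$ are smoothly concordant, then $c(K_0)=c(K_1)$.
\end{thm}

This coefficient has been related to Floer theory before, through rank bounds \cite{HM,BH} and, for braids, through the Upsilon invariant \cite{FH}. However, it is not determined by the knot Floer complex. The L-space knots $T_{3,4}$ and $(T_{2,3})_{2,3}$ have the same complex, and their coefficients are $1/12$ and $1/6$.

In Section \ref{s:app} we deduce Baker's conjecture for the knots of the simple singularities $A_{2g}$, $E_6$ and $E_8$:

\begin{thm}\label{thm:ADE}
Let $J$ be one of the torus knots $T_{2,2g+1}$ $(g\ge 1)$, $T_{3,4}$, $T_{3,5}$. Any tight fibered knot smoothly concordant to $J$ is isotopic to $J$.
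\end{thm}

For instance, Misev \cite{Misev} constructed infinitely many tight fibered knots with the Seifert form of $T_{2,2g+1}$, for each $g\ge2$, and showed that they are not ribbon concordant to each other. By Theorem \ref{thm:ADE}, none of them other than the torus knot itself is concordant to $T_{2,2g+1}$.

The second application has no restriction on the knots involved.

\begin{thm}\label{thm:prime}
A prime tight fibered knot is not smoothly concordant to a composite tight fibered knot. In particular, a connected sum of two or more nontrivial positive L-space knots is not concordant to a positive L-space knot.
\end{thm}

Krcatovich \cite{Krcatovich} proved that L-space knots are prime, and Livingston \cite{Livingston} proved the last assertion for connected sums of torus knots.

\subsection{Symmetric products and traces}

Auroux \cite{Auroux} organizes bordered Heegaard-Floer theory around the partially wrapped Fukaya categories of the symmetric products $\Sym^k(F)$, $0\le k\le 2g$, of a genus $g$ surface $F$ with one boundary component. A cobordism between surfaces acts on each of these categories. For the complement of a Seifert surface, the categorical trace of the action on $\Sym^k(F)$ is the knot Floer homology $k$ steps from the extreme Alexander grading \cite{LOT}.

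The two halves of our argument correspond to the cases $k=0$ and $k=1$. Since $\Sym^0(F)$ is a point, a cobordism acts on it by a vector space, and gluing is the tensor product. Correspondingly, a concordance acts on the extreme knot Floer group by the trace of a matrix $M$, and its $n$-fold cyclic cover acts by $\tr(M^n)$ (Sections \ref{s:cut} and \ref{s:trace}). Tightness gives $\tr(M)=1$, so that $\tr(M^n)=1$ over $\Z_2$ whenever $n$ is a power of $2$. This survives twisting along the boundary of the fiber. On the other hand $\Sym^1(F)=F$, and the differential from $k=1$ to $k=0$ detects whether a monodromy is right-veering \cite{BVV,BNS}. Applying this test to the twisted covers recovers $c(\varphi)$.

Traces attached to a hypersurface in a 4-manifold appear in Fr\o yshov's work \cite{Froyshov}, and trace formulas in sutured Floer theory are due to Juh\'asz and Zemke \cite{JZ}. Tensor powers in characteristic 2 were applied to branched covers by Lipshitz and Treumann \cite{LT}. We phrase the naturality statements in sutured language, where the four-dimensional functoriality that we need is established.

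\begin{caveat*}
We do not prove Baker's conjecture in general, and we do not answer Rudolph's question. For the torus knots not covered by Theorem \ref{thm:ADE} we obtain only Proposition \ref{prop:torus}.
\end{caveat*}

\section{The two lowest symmetric products}\label{s:sym}

All Floer homology groups have coefficients in $\Z_2$. Fix $g\ge1$. In this section, a {\it surface} is compact, connected and oriented, has genus $g$, and has one boundary component with a fixed parametrized collar. Diffeomorphisms between surfaces are the identity on these collars.

\subsection{Slabs and $\Sym^0(F)$}

A {\it slab} from $F$ to $F'$ is a compact connected oriented 3-manifold $Q$ with
$$\partial Q=-F\cup (S^1\times[0,1])\cup F'.$$
We call $F,F'$ its {\it faces} and the annulus its {\it side}. We view $Q$ as a balanced sutured manifold with a single suture, isotopic to the core of the side. A product slab has $\SFH=\Z_2$, with generator denoted by $1$.

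Slabs can be glued along their faces, either in a row or in a circle. A row is again a slab. A circle is a manifold $E$ with torus boundary, and two fixed points of $S^1$ sweep out two curves on $\partial E$ which we take as sutures. Then $E$ is the exterior of a null-homologous knot with meridional sutures, and every face is a Seifert surface. We write $\SFH(E,i)$ for the knot Floer homology in Alexander grading $i$ with respect to these surfaces.

The products of $k$ arcs from a basis of arcs of $F$ are Lagrangians in $\Sym^k(F)$, and their endomorphism algebra is the strands algebra $\A(F,k)$ \cite[Theorem 1.2]{Auroux}. A slab determines a bimodule over these algebras for each $k$. Gluing in a row corresponds to the derived tensor product, and closing up a circle corresponds to Hochschild homology (\cite[Theorem 1]{Zarev}, \cite[Theorem 14]{LOT}). For $k=0$ the only product of arcs is the empty one, so $\A(F,0)=\Z_2$. The bimodule is then a chain complex, whose homology is $\SFH(Q)$ \cite{Zarev}. Hence, if $Q_1,\dots,Q_r$ are glued in a row to form $Q$, or in a circle to form $E$, then
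\begin{equation}\label{eq:dim}
\dim\SFH(Q)=\prod_i\dim\SFH(Q_i)=\dim\SFH(E,-g).
\end{equation}
These equalities also follow from Juh\'asz's decomposition theorem \cite{Ju1}.

We need a natural form of (\ref{eq:dim}). A {\it cobordism rel boundary} between sutured manifolds $Q$ and $Q'$ is a compact connected oriented 4-manifold $W$ with $\partial W=-Q\cup(\partial Q\times[0,1])\cup Q'$, along which the sutures are constant. It induces a map $F_W:\SFH(Q)\to\SFH(Q')$, compatibly with composition \cite{Ju2}.

\begin{prop}\label{prop:glue}
For slabs $Q_1,\dots,Q_r$ glued in a row to form $Q$, or in a circle to form $E$, there are isomorphisms
$$\mu:\bigotimes_i\SFH(Q_i)\to\SFH(Q),\qquad \Theta:\bigotimes_i\SFH(Q_i)\to\SFH(E,-g)$$
with the following properties.
\begin{enumerate}
\item Gluing in stages gives the same map as gluing all at once.
\item The maps are natural under diffeomorphisms of the $Q_i$ which are the identity near the sides and carry one system of gluing maps to another.
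\item If cobordisms rel boundary $W_i$ from $Q_i$ to $Q_i'$ are glued in a circle to form a cobordism $W$ from $E$ to $E'$, then $F_W\circ\Theta=\Theta\circ\bigotimes_iF_{W_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
Give each face the dividing set consisting of one arc, which cuts off a half-disc inside the collar. The half-disc can be given either sign, and we use the same sign on all faces. Isotope the suture of each slab so that it meets the faces in these arcs. Identifying faces is then a gluing along convex surfaces with boundary-parallel dividing sets. We define $\mu$ and $\Theta$ to be the gluing maps of Honda, Kazez and Mati\'c \cite[Theorem 1.3]{HKM3}, using $\SFH(\bigsqcup Q_i)=\bigotimes\SFH(Q_i)$.

For boundary-parallel dividing sets, the gluing map is the inclusion of the direct summand given by the corresponding sutured decomposition (\cite[\S6]{HKM3}, \cite[\S6]{HKM2}, \cite{Ju1}). In the case of $\Theta$ this summand lies in Alexander grading $g$ or $-g$, according to the sign of the half-discs. We choose the sign which gives $-g$. Thus $\mu$ and $\Theta$ are injective, and they are isomorphisms by (\ref{eq:dim}).

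Property (1) is the composition law for gluing maps \cite[\S6]{HKM3}. Property (2) is their naturality, since the diffeomorphisms in question preserve the sutures and the dividing sets. In (3), the two sides are induced by the same sutured cobordism, in which the faces are joined either before or after the $W_i$. They agree because sutured Floer homology is a monoidal functor on sutured cobordisms \cite{Ju2}.
\end{proof}

\subsection{Right-veering monodromy and $\Sym^1(F)$}

Let $T$ be the right-handed Dehn twist about $\partial F$. A mapping class $\psi$ of $F$ is {\it right-veering} if it sends no properly embedded arc to the left at one of its endpoints. We use the following standard facts \cite{HKM1,IK}:
\begin{itemize}
\item $c(\psi^nT^{-l})=n\,c(\psi)-l$ for all integers $n,l$;
\item $\psi$ is right-veering if $c(\psi)>0$, and is not right-veering if $c(\psi)<0$;
\item the monodromy of an open book supporting a tight contact structure is right-veering.
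\end{itemize}

Let $Y_\psi$ be the closed manifold with open book $(F,\psi)$. Let $E(\psi)$ be the exterior of the binding in $-Y_\psi$, with meridional sutures. The binding and the page define the Alexander filtration $\F_i(\psi)$ of $\widehat{CF}(-Y_\psi)$. Its levels below $-g$ are acyclic, and
$$H_*(\F_{-g}(\psi))=\SFH(E(\psi),-g)=\Z_2.$$
We denote the generator by $\cc(\psi)$. Its image in $\widehat{HF}(-Y_\psi)$ is the contact invariant of the open book \cite{OSc}. Whether it survives to the next level of the filtration is decided by the action of $\psi$ on arcs:

\begin{thm}[Baldwin--Vela-Vick \cite{BVV}, Baldwin--Ni--Sivek \cite{BNS}]\label{thm:BNS}
The image of $\cc(\psi)$ in $H_*(\F_{1-g}(\psi))$ is nonzero if and only if $\psi$ is right-veering.
\end{thm}

Let $W$ be a cobordism rel boundary from $E(\psi_0)$ to $E(\psi_1)$, where both pages have genus $g$. We say that $W$ {\it respects the pages} if the closed surface formed by the two pages and an annulus in $\partial E(\psi_0)\times[0,1]$ is null-homologous in $W$.

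Filling in the boundary gives a cobordism from $-Y_{\psi_0}$ to $-Y_{\psi_1}$, built from handles attached away from the binding. Its handle maps, summed over spin$^c$ structures, define a chain map
\begin{equation}\label{eq:filtered}
f_W:\widehat{CF}(-Y_{\psi_0})\to\widehat{CF}(-Y_{\psi_1})
\end{equation}
\cite{OS4}. These maps count curves avoiding the base point $w$, and those which also avoid the second base point $z$ define $F_W$. In each spin$^c$ structure, the shift of the Alexander filtration is half the pairing of $c_1$ with the closed surface above \cite{Zemke}. So if $W$ respects the pages, then $f_W$ is filtered and induces $F_W$ on the associated graded homology.

\begin{lem}\label{l:veer}
Assume that $W$ respects the pages and that $F_W(\cc(\psi_0))=\cc(\psi_1)$. If $\psi_1$ is right-veering, then so is $\psi_0$.
\end{lem}

\begin{proof}
The map $f_W$ sends the image of $\cc(\psi_0)$ in $H_*(\F_{1-g}(\psi_0))$ to the image of $\cc(\psi_1)$ in $H_*(\F_{1-g}(\psi_1))$. If the latter is nonzero then so is the former, and Theorem \ref{thm:BNS} applies.
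\end{proof}

\section{Cutting a concordance}\label{s:cut}

Let $K_0$ and $K_1$ be concordant tight fibered knots, with fibers $F_0,F_1$ and monodromies $\varphi_0,\varphi_1$. They have the same genus $g=\tau(K_i)$. If $g=0$ both are unknots, so we assume $g\ge1$. Let $X$ be the exterior of the mirror image of the concordance. It is a cobordism rel boundary from $E(\varphi_0)$ to $E(\varphi_1)$. It has the homology of a circle, so it respects the pages.

\begin{lem}\label{l:nonzero}
$F_X(\cc(\varphi_0))=\cc(\varphi_1)$.
\end{lem}

\begin{proof}
The filled cobordism is $S^3\times[0,1]$, so $f_X$ induces the identity on $\widehat{HF}(S^3)=\Z_2$ (compare \cite{JM}). Since $K_0$ is tight, $\cc(\varphi_0)$ represents the generator of this group. Its image under $f_X$ is therefore a nonzero element of $H_*(\F_{-g}(\varphi_1))=\Z_2$.
\end{proof}

Let $\Pi_i$ be the product slab obtained by cutting $E(\varphi_i)$ along a fiber. We identify both of its faces with $F_i$, so that gluing them by the identity recovers $E(\varphi_i)$.

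\begin{lem}\label{l:cut}
There are slabs $P$ from $F_0$ to $F_1$ and $Q$ from $F_1$ to $F_0$, and cobordisms rel boundary
$$Z_-:\ \Pi_0\to P\cup_{F_1}Q,\qquad Z_+:\ Q\cup_{F_0}P\to\Pi_1,$$
with the following property. Let $X_-$ be obtained from $Z_-$ by identifying its two copies of $F_0\times[0,1]$, and let $X_+$ be obtained from $Z_+$ by identifying its two copies of $F_1\times[0,1]$. Then $X$ is $X_-$ followed by $X_+$.
\end{lem}

\begin{proof}
Choose coordinates $(x,\theta,s)\in S^1\times S^1\times[0,1]$ on the vertical boundary of $X$. We arrange that the sutures lie at two fixed values of $x$, and that the fibrations of both ends restrict to $\theta$. Since $X$ is a homology circle, the resulting map $\partial X\to S^1$ extends over $X$. We may assume that $0$ is a regular value of the extension. Let $N$ be the component of its preimage which meets $\partial X$. This is a two-sided hypersurface, bounded by a fiber at each end and by the annulus $\{\theta=0\}$.

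Let $N^\circ$ be the complement in $N$ of a thin open collar of $F_1$. Let $X_-$ be a regular neighborhood of $E(\varphi_0)\cup N^\circ$, and let $X_+$ be the closure of its complement. The intersection of $X_-$ with the vertical boundary can be taken of the form $\{s\le h(\theta)\}$ with $0<h<1$. After reparametrizing $s$, both $X_-$ and $X_+$ are therefore cobordisms rel boundary.

Their common level $E'$ has three kinds of pieces: a pushed-in copy of $E(\varphi_0)$ minus a neighborhood of the fiber over $0$, two parallel copies of $N^\circ$, and a thickened copy of $F_1$ joining these two copies. Thus $E'$ contains two disjoint Seifert surfaces. One is the pushed-in fiber of $E(\varphi_0)$ over $\pi$, which we call $F_0$. The other is $N\cap E'$, which we call $F_1$. They cut $E'$ into two slabs $P$ and $Q$, each of which is a copy of $N$ with collars attached.

By construction $X_-$ contains a product $F_0\times[0,1]$ joining a fiber of $E(\varphi_0)$ to $F_0\subset E'$. Likewise $X_+$ contains the product $N\cap X_+=F_1\times[0,1]$, joining $F_1\subset E'$ to a fiber of $E(\varphi_1)$. Cutting $X_-$ and $X_+$ along these products gives $Z_-$ and $Z_+$.
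\end{proof}

\section{The trace formula}\label{s:trace}

Set $V=\SFH(P)$ and $V'=\SFH(Q)$. Using Proposition \ref{prop:glue}, the two halves of the concordance determine a vector and a covector,
$$u=\mu^{-1}F_{Z_-}(1)\in V\otimes V',\qquad \epsilon=F_{Z_+}\circ\mu:\ V'\otimes V\to\Z_2.$$
Write $u=\sum_iv_i\otimes v_i'$, and define $M:V\to V$ by
$$M(v)=\sum_i\epsilon(v_i'\otimes v)\,v_i.$$

Gluing $n$ copies of $\Pi_i$ in a circle gives $E(\varphi_i^n)$. Let $t=T^{\pm1}$ be the boundary twist whose insertion in one of the gluings multiplies the monodromy by $T^{-1}$. The sign is fixed by our orientation conventions, and is the same for $F_0$ and $F_1$. We take $t$ to be supported in an annulus just inside the fixed collar.

The product of this annulus with $[0,1]$ embeds in $P$, parallel to the side. Hence $t\times\mathrm{id}$ extends to a diffeomorphism $D$ of $P$, which is the identity near the side and restricts to $t$ on both faces. Since $V$ is a finite set, the induced automorphism $D_*$ of $V$ has finite order. We call this order $d$.

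\begin{prop}\label{prop:trace}
For every $n\ge1$ and every $l\in d\Z$, there is a cobordism rel boundary $X_{n,l}$ from $E(\varphi_0^nT^{-l})$ to $E(\varphi_1^nT^{-l})$ which respects the pages and satisfies
$$F_{X_{n,l}}\bigl(\cc(\varphi_0^nT^{-l})\bigr)=\tr(M^n)\,\cc(\varphi_1^nT^{-l}).$$
Moreover $X_{1,0}=X$.
\end{prop}

\begin{proof}
{\bf Step 1: The cobordism.}
Consider two ways of gluing the $2n$ slabs $P,Q,\dots,P,Q$ in a circle. In $E'_{n,l}$, the last $Q$ is glued to the first $P$ by $t^l$. In $E''_{n,l}$, the first $P$ is glued to the first $Q$ by $t^l$. All other gluing maps are the identity.

In $E'_{n,l}$ the twist occurs along a copy of $F_0$. Therefore $n$ copies of $Z_-$, glued in a circle with one twist $t^l\times\mathrm{id}$, form a cobordism $W_-$ from $E(\varphi_0^nT^{-l})$ to $E'_{n,l}$. In $E''_{n,l}$ the twist occurs along a copy of $F_1$. In the same way, $n$ copies of $Z_+$ form a cobordism $W_+$ from $E''_{n,l}$ to $E(\varphi_1^nT^{-l})$.

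Applying $D^{-l}$ to the first $P$ and the identity to all other slabs defines a diffeomorphism $G:E'_{n,l}\to E''_{n,l}$, which is the identity near the boundary. We let $X_{n,l}$ be $W_-$ followed by $W_+$, joined by $G$. The two pages are joined by products to copies of $F_0$ and $F_1$ in the middle level, and these copies cobound a slab. So $X_{n,l}$ respects the pages. By Lemma \ref{l:cut}, $X_{1,0}=X$.
\medskip

{\bf Step 2: The induced map.}
Since $\Theta$ is an isomorphism, at either end we have $\cc=\Theta(1\otimes\dots\otimes1)$. By parts (3) and (1) of Proposition \ref{prop:glue}, the map $F_{W_-}$ sends $\cc(\varphi_0^nT^{-l})$ to
\begin{equation}\label{eq:middle}
\Theta(u^{\otimes n})=\sum_{i_1,\dots,i_n}\Theta\bigl(v_{i_1}\otimes v'_{i_1}\otimes\dots\otimes v_{i_n}\otimes v'_{i_n}\bigr)\in\SFH(E'_{n,l},-g).
\end{equation}
By part (2), $G$ acts on this expression by applying $D_*^{-l}$ to the first factor. As $d$ divides $l$, we obtain the same expression in $\SFH(E''_{n,l},-g)$.

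Now regroup the slabs of $E''_{n,l}$ into $n$ copies of $Q\cup_{F_0}P$, joining each $Q$ to the next $P$ around the circle. By parts (1) and (3) again, $F_{W_+}$ sends (\ref{eq:middle}) to $\cc(\varphi_1^nT^{-l})$ multiplied by
$$\sum_{i_1,\dots,i_n}\epsilon(v'_{i_1}\otimes v_{i_2})\,\epsilon(v'_{i_2}\otimes v_{i_3})\cdots\epsilon(v'_{i_n}\otimes v_{i_1})=\tr(M^n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{l:nonzero} and the case $(n,l)=(1,0)$ of Proposition \ref{prop:trace}, we have $\tr(M)=1$. In characteristic $2$, every matrix $A$ satisfies $\tr(A^2)=\tr(A)^2$. Hence $\tr(M^n)=1$ whenever $n$ is a power of $2$.

Suppose that $c(\varphi_0)<c(\varphi_1)$. If $n$ is a sufficiently large power of $2$, there is a multiple $l$ of $d$ such that
$$n\,c(\varphi_0)<l<n\,c(\varphi_1).$$
Then $\varphi_1^nT^{-l}$ is right-veering and $\varphi_0^nT^{-l}$ is not. But by Proposition \ref{prop:trace}, the cobordism $X_{n,l}$ satisfies the hypotheses of Lemma \ref{l:veer}. This is a contradiction, so $c(\varphi_0)\ge c(\varphi_1)$.

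Since concordance is symmetric and both knots are tight, the same argument gives $c(\varphi_1)\ge c(\varphi_0)$.
\end{proof}

\begin{rem}
The ambient manifold $S^3\times[0,1]$ enters only through the homology of $X$ and through Lemma \ref{l:nonzero}. An integer homology cobordism from $S^3$ to itself also induces the identity on $\widehat{HF}$. So all our results hold for concordances in such cobordisms.
\end{rem}

\section{Primeness and torus knots}\label{s:app}

The JSJ piece of a nontrivial knot exterior which contains the boundary is called the {\it outermost} piece. If the knot is composite, this piece is a composing space. If the knot is prime, it is a torus knot exterior, a cable space, or hyperbolic. We regard torus knots as cables of the unknot. The following lemma collects standard facts; compare \cite{KR}.

\begin{lem}\label{l:values}
Let $K$ be a tight fibered knot of genus $g\ge1$.
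\begin{enumerate}
\item If $K$ is composite, then $c(K)=0$.
\item If $K$ is a $(p,q)$-cable with winding number $p\ge2$, then $q\ge1$ and $c(K)=1/pq$.
\item If the outermost piece is hyperbolic, then $c(K)=k/m$ for integers $k\ge1$ and $1\le m\le4g-2$.
\end{enumerate}
\end{lem}

\begin{proof}
The outermost piece is the mapping torus of $\varphi$ on the component $S$ of the Nielsen--Thurston decomposition of $F$ which contains $\partial F$. As $\varphi$ is right-veering, $c(K)\ge0$.

In cases (1) and (2), $\varphi$ is periodic on $S$, and $c(K)$ is the reciprocal of the slope of the Seifert fiber on the boundary torus. This fiber is the meridian in case (1), and has slope $pq$ in case (2).

In case (3), $\varphi$ is pseudo-Anosov on $S$. Its invariant foliation has $m\ge1$ prongs at $\partial F$, and $c(K)=k/m$ for an integer $k$. If $k=0$, then $\varphi$ fixes the prongs at $\partial F$ and sends some arcs to the left \cite[\S3]{HKM1}. So $k\ge1$. Let $m_i\ge1$ be the numbers of prongs at the other boundary components of $S$, and $p_j\ge3$ those at the interior singularities. The Euler--Poincar\'e formula gives
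$$m+\sum_im_i+\sum_j(p_j-2)=-2\chi(S)\le-2\chi(F)=4g-2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
By Lemma \ref{l:values}, $c$ is positive on prime tight fibered knots and zero on composite ones. The first assertion follows from Theorem \ref{thm:main}. For the second, recall that nontrivial positive L-space knots are tight fibered \cite{Hedden} and prime \cite{Krcatovich}. The unknot is excluded by $\tau$.
\end{proof}

\begin{prop}\label{prop:torus}
Let $K$ be a tight fibered knot which is concordant but not isotopic to $T_{p,q}$, where $p,q\ge2$. Then the outermost piece of $K$ is hyperbolic, and $(p-2)(q-2)\ge4$.
\end{prop}

\begin{proof}
The genus $g$ of $K$ satisfies $2g=(p-1)(q-1)$. By Theorem \ref{thm:main} we have $c(K)=1/pq$, so $K$ is prime.

The Alexander polynomial of $T_{p,q}$ is the product of the cyclotomic polynomials $\Phi_e$, over the divisors $e$ of $pq$ which divide neither $p$ nor $q$. These factors are distinct, irreducible and symmetric. By the Fox--Milnor condition each of them divides $\Delta_K$. Comparing degrees gives $\Delta_K=\Delta_{T_{p,q}}$.

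Suppose that $K$ is the $(p',q')$-cable of a knot $J$, with $p'\ge2$. Then $J$ is fibered, $p'q'=pq$ by Lemma \ref{l:values}, and
$$\Delta_{T_{p,q}}(x)=\Delta_J(x^{p'})\,\Delta_{T_{p',q'}}(x).$$
Neither $\Phi_p$ nor $\Phi_q$ divides the left-hand side, so neither divides $\Delta_{T_{p',q'}}$. Therefore each of $p$ and $q$ divides $p'$ or $q'$.

If $p$ and $q$ divide the same one of these numbers, then $(p',q')=(pq,1)$. In that case the degree $2g$ is a multiple of $pq$, which is impossible since $0<2g<pq$. Otherwise $\{p',q'\}=\{p,q\}$ and $\Delta_J=1$. Then the fibered knot $J$ is trivial and $K=T_{p,q}$, contrary to our assumption.

Thus the outermost piece is hyperbolic. By Lemma \ref{l:values}, $1/pq=k/m$ with $k\ge1$ and $m\le4g-2$. It follows that
$$pq\le4g-2=2pq-2p-2q,$$
which is the stated inequality.
\end{proof}

Theorem \ref{thm:ADE} follows, since $(p-2)(q-2)\le3$ for the pairs $(2,2g+1)$, $(3,4)$ and $(3,5)$.

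\begin{rem}
For a general torus knot one would like to take $n$ divisible by $pq$ in Proposition \ref{prop:trace}, so that the twisted monodromy of $T_{p,q}$ becomes the identity. Our argument does not show that $\tr(M^n)$ is nonzero for such $n$. This is where the method stops.
\end{rem}

\end{document}
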